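\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Log canonical models and $\mu$-Zariski pairs of surfaces}
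\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if two isolated surface singularities in $\C^3$ lie in the same path-connected component of the $\mu$-constant stratum, then the complements in $\PP^2$ of their tangent cones are homotopy equivalent, and so are the Milnor fibres of their initial forms. Nothing else is assumed; in particular, the tangent cones may be non-reduced. The complement cannot be replaced by the embedded curve: we construct a Zariski pair of tangent cones inside one $\mu$-constant family. The proof rests on a theorem valid in all dimensions, namely that a $\mu$-constant family has a simultaneous embedded log canonical modification. We deduce it from a Schwarz lemma for the Weil--Petersson metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $g_0$ and $g_1$ be germs of functions on $(\C^3,\mathbf 0)$ defining isolated surface singularities. Let $f_0,f_1$ be their initial forms, and let $C_0,C_1\subseteq\PP^2$ be the zero sets of these forms. The two curves are a \emph{Zariski pair} if they have the same combinatorics while $(\PP^2,C_0)$ and $(\PP^2,C_1)$ are not homeomorphic. Following Oka \cite{O3}, we call $(g_0,g_1)$ a \emph{$\mu$-Zariski pair} if the germs have the same monodromy zeta-function but lie in different path-connected components of the $\mu$-constant stratum. A \emph{$\mu^*$-Zariski pair} is defined likewise, for two germs in one $\mu^*$-constant stratum.

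Eyral and Oka \cite[Theorem 5.1]{EO} showed that a Zariski pair of curves gives a $\mu^*$-Zariski pair when the $f_j$ are reduced and convenient, $g_j=f_j+z_1^{d+m}$, and the singularities of the curves are Newton non-degenerate. Other classes of germs are treated by Eyral, Ishikawa and Oka \cite{EIO} and by these authors with Turhan \cite{EIOT}. There the path is only required to be $\mu$-constant, but it must stay in a space of polynomials with a prescribed Newton boundary. Along a general $\mu$-constant path the embedded type of a non-reduced tangent cone can change, as Artal Bartolo, Fern\'andez de Bobadilla, Luengo and Melle-Hern\'andez discovered \cite{ABLM}. On the other hand, the work of Fern\'andez de Bobadilla and Pe\l ka \cite{FP} shows that the multiplicity and the mod $2$ Betti numbers of the Milnor fibre of the initial form are preserved.

Our goal is a separation theorem for the whole $\mu$-constant stratum and for arbitrary germs. We prove the following (see Theorems \ref{main} and \ref{sharp}).
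\begin{enumerate}
\item If $g_0$ and $g_1$ are joined by a $\mu$-constant path, then $\PP^2\setminus C_0$ and $\PP^2\setminus C_1$ are homotopy equivalent, and so are $f_0^{-1}(1)$ and $f_1^{-1}(1)$.
\item If they are joined by a $\mu^*$-constant path, then $(\PP^2,C_0)$ and $(\PP^2,C_1)$ are homeomorphic.
\item There is a $\mu^*$-Zariski pair, with $(C_0,C_1)$ a Zariski pair, whose members are joined by a $\mu$-constant path.
\end{enumerate}
Assertion (1) is the main result. For instance, curves with different fundamental groups give germs in different components of the $\mu$-constant stratum, whatever multiplicities and higher order terms are chosen. It also proves, for $\mu$-constant families of surfaces, the homotopy invariance of the Milnor fibre of the initial form, which was conjectured in \cite{BFLN} for topologically equivalent germs. Assertion (2) is much easier, and contains the separation statement of \cite{EO}. Assertion (3) shows that the conclusion of (2) fails under the hypothesis of (1).

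The key to (1) is Theorem \ref{simult}, which says that the log canonical modifications of the pairs $(\C^n,g_t^{-1}(0))$ fit together in a $\mu$-constant family. For Newton non-degenerate families there is even a simultaneous embedded resolution \cite{LMS}. For $n=3$, a counterpart concerning the abstract surfaces $g_t^{-1}(0)$ is the central step in the recent solution of the $\mu$-constant problem \cite{OA}, which we do not use. Our proof compactifies the levels $g_t=c$. They are smooth for $c\neq0$, and the negatively curved metric of To and Yeung \cite{TY} prevents their stable limit from jumping with $t$. This is an analogue of the extension theorem of de Jong and Oort for curves \cite{dJO}.

To pass from birational geometry to homotopy we use the Gerstenhaber--Rothaus theorem on equations over groups. This idea comes from Gordon's work on ribbon concordance \cite{Go}.

\tableofcontents

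\section{Known results on families, models and groups}

This section collects the results that we quote. Throughout the paper $n\geq3$, and $\mathbf z=(z_1,\dots,z_n)$ are coordinates on $\C^n$.

\subsection{Algebraic $\mu$-constant families}\label{families}

\begin{definition}
An \emph{algebraic $\mu$-constant family} is a regular function $g(\mathbf z,t)=g_t(\mathbf z)$ on $\C^n\times T$, where $T$ is a smooth connected algebraic curve, such that $g_t(\mathbf 0)=0$ and the Milnor number $\mu$ of $g_t$ at $\mathbf 0$ is finite, positive and independent of $t$.
\end{definition}

A germ with Milnor number $\mu$ is right equivalent to its $(\mu+1)$-jet, and has the same initial form. In the space of these jets the $\mu$-constant and $\mu^*$-constant strata are Zariski locally closed, by semicontinuity. Two points of one connected component are therefore joined by a chain of irreducible algebraic curves in the stratum (compare \cite[\S4]{EO}). After normalizing these curves, we need only consider algebraic families.

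We write $f_t$ for the initial form of $g_t$, and we put
\[
C_t:=\{f_t=0\}_{\rm red}\subseteq\PP^{n-1},\qquad U_t:=\PP^{n-1}\setminus C_t,\qquad \widetilde U_t:=f_t^{-1}(1).
\]

\begin{theorem}[Fern\'andez de Bobadilla--Pe\l ka]\label{thmFP}
In a $\mu$-constant family, the degree $d$ of $f_t$ and the mod $2$ Betti numbers of $\widetilde U_t$ are independent of $t$.
\end{theorem}

The first assertion is \cite[Theorem 1.1]{FP}, and the second is contained in its proof. Indeed, it is shown there that the Floer homology of the $d$th iterate of the monodromy is independent of $t$, and is the limit of a spectral sequence with the same first page as McLean's \cite{McL}. That page is built from the exceptional divisors whose multiplicity divides $d$. The only one is the divisor of the point blowing-up. So the Floer homology is $H^{BM}_*(\widetilde U_t;\Z/2)$, up to a shift depending only on $n$ and $d$ (see also \cite{BFLN}).

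Since $\widetilde U_t\to U_t$ is a $d$-fold covering, $\chi(U_t)$ is constant too.

\subsection{Log canonical modifications}\label{lcmod}

We use the terminology of \cite{K1} and abbreviate ``log canonical'' to ``lc''. Let $V$ be a reduced divisor on a smooth variety $\Omega$. The \emph{lc modification} of $(\Omega,V)$ is the projective birational morphism $\pi\colon Y\to\Omega$ such that, with $D:=\pi^{-1}(V)_{\rm red}$, the pair $(Y,D)$ is lc, $K_Y+D$ is $\pi$-ample, and $\pi$ is an isomorphism where $(\Omega,V)$ is lc. It exists by \cite[Theorem 1.1]{OX}, and it is the relative lc model of any log resolution with reduced boundary. We need three further facts.
\begin{enumerate}
\item[(L1)] Let $(Y,D)$ be lc and projective over a base, with $D$ reduced, $Y\setminus D$ smooth and $K_Y+D$ relatively ample. Then $Y$ is determined by $Y\setminus D$, being the relative Proj of its algebra of pluricanonical forms with logarithmic poles.
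\item[(L2)] Let $E$ be a divisor with log discrepancy $<1$ over a klt pair. Then there is a projective birational morphism from a $\Q$-factorial variety on which $E$ appears, with no exceptional divisor other than $E$ \cite[Corollary 1.4.3]{BCHM}.
\item[(L3)] Let $\varphi$ be plurisubharmonic on a ball, and let $h$ be holomorphic on a hyperplane section, with $|h|^{2/m}e^{-\varphi}$ integrable there. Then $h$ has a holomorphic extension $H$ with $|H|^{2/m}e^{-\varphi}$ integrable on the ball \cite[Proposition 0.2]{BP}.
\end{enumerate}

\subsection{Stable varieties and the Weil--Petersson metric}

Stable varieties of fixed dimension and volume have a proper Deligne--Mumford moduli stack with projective coarse space. If $\cX\to P$ is a stable family over a smooth base and $\Delta\subseteq P$ is a simple normal crossing divisor, then $\cX$ together with the pull-back of $\Delta$ is an lc pair. For these facts see \cite{K2}. Let $\overline M$ be the closure, in the coarse space, of the locus of smooth varieties.

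\begin{theorem}[Patakfalvi--Xu \cite{PX}; Song--Sturm--Wang \cite{SSW}]\label{thmSSW}
The CM $\Q$-line bundle $\lambda$ on $\overline M$ is ample. It has a hermitian metric with bounded local potentials whose curvature, on the base of any smooth family, is a fixed positive multiple of the Weil--Petersson form.
\end{theorem}

\begin{theorem}[To--Yeung \cite{TY}]\label{thmTY}
Consider a family of canonically polarized manifolds over a complex manifold, with everywhere injective Kodaira--Spencer map. Then the base has a Finsler metric which dominates the Weil--Petersson metric and whose holomorphic sectional curvature is bounded above by a negative constant.
\end{theorem}

The domination is part of the construction. A power of their metric is a positive linear combination of powers of generalized Weil--Petersson pseudo-metrics, the first of which is the usual one.

\subsection{Equations over sofic groups}\label{groups}

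We use the following facts.
\begin{enumerate}
\item[(G1)] Residually finite groups are sofic. A group with a sofic normal subgroup and amenable quotient is sofic \cite{ES}. The fundamental group of a graph of groups with sofic vertex groups and amenable edge groups is sofic \cite{CHR}.
\item[(G2)] Let $G$ be sofic, let $F_k$ be free of rank $k$, and let $r_1,\dots,r_k\in G*F_k$ have a non-singular matrix of exponent sums. Then $G$ injects into $(G*F_k)/\langle\!\langle r_1,\dots,r_k\rangle\!\rangle$. This is the theorem of \cite{GR}, extended by an ultraproduct argument in \cite[\S10]{Pe}.
\item[(G3)] For any group $G$, a surjective endomorphism of the module $(\Z G)^k$ is injective \cite{Ka}.
\end{enumerate}

\section{A simultaneous log canonical modification}

Throughout this section, $g$ is an algebraic $\mu$-constant family and $0$ is a point of $T$. After shrinking $T$, we may assume that $t$ is a regular function on $T$ with a simple zero at $0$ and no other zero. Put $\Sigma:=\{\mathbf 0\}\times T$. By conservation of the Milnor number, $\Sigma$ has a Zariski open neighbourhood $\Omega\subseteq\C^n\times T$ in which the $g_t$ have no critical point outside $\Sigma$. Let
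\[
\pi\colon(\cY,D)\to\Omega
\]
be the lc modification of $(\Omega,\{tg=0\})$. It is an isomorphism outside $\Sigma$.

\begin{theorem}\label{simult}
No exceptional divisor of $\pi$ lies over $t=0$.
\end{theorem}

We first prove an extension property of stable families.

\begin{proposition}\label{extension}
Let $P$ be a smooth algebraic surface with local parameters $(c,t)$ at a point $o$. Consider a smooth projective family of canonically polarized manifolds over $P\setminus\{c=0\}$, whose Kodaira--Spencer map is injective near $o$. Then, over an \'etale neighbourhood of $o$ and after a base change $c=s^N$, it extends to a stable family.
\end{proposition}

\begin{proof}
The family defines a rational map $P\dashrightarrow\overline M$, which is regular in a punctured neighbourhood of $o$. Embed $\overline M$ by sections $\sigma_j$ of a power of $\lambda$. The pull-back of this line bundle extends over $o$. Let $\mathbf e$ be a local generator, and write the pull-back of $\sigma_j$ as $\phi_j\mathbf e$. The functions $\phi_j$ are regular at $o$ and have no common zero near $o$, except possibly $o$ itself. By Theorem \ref{thmSSW}, $\log\sum\|\sigma_j\|^2$ is bounded on $\overline M$. Hence
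\begin{equation}\label{potential}
u:=-\log\|\mathbf e\|^2=\log\sum_j|\phi_j|^2+O(1),
\end{equation}
and on $\{c\neq0\}$ the function $u$ is a potential of a multiple of the Weil--Petersson form.

Apply Theorem \ref{thmTY} to the base $\{0<|c|<r,\ |t|<2r\}$, with $r$ small. The Ahlfors--Schwarz lemma bounds the Finsler metric on each disc $c=\mathrm{const}$ by a multiple of the Poincar\'e metric, with a factor independent of $c$. So there is a constant $A$ such that
\[
\frac{\partial^2u}{\partial t\,\partial\bar t}\leq A\qquad\text{for }0<|c|<r,\ |t|\leq r.
\]
Thus $u-A|t|^2$ is superharmonic in $t$, and
\[
u(c,0)\geq\min_{|t|=r}u(c,t)-Ar^2 .
\]
By \eqref{potential}, the right-hand side stays bounded as $c\to0$. Therefore the $\phi_j$ do not all vanish at $o$, and $P\dashrightarrow\overline M$ is regular at $o$.

\'Etale locally near the image of $o$, the moduli stack is a quotient $[W/\Gamma]$ by a finite group. Our family gives a $\Gamma$-torsor over $\{c\neq0\}$ with an equivariant map to $W$. By Abhyankar's lemma, this torsor becomes trivial on an \'etale neighbourhood of $o$ after a base change $c=s^N$. We obtain a map from $\{s\neq0\}$ to $W$. It extends over $s=0$, because its composite with the finite map $W\to W/\Gamma$ extends and the source is normal. The required family is the pull-back of the one over $W$.
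\end{proof}

\begin{proof}[Proof of Theorem \ref{simult}]
Extend $\pi$ by the identity to a modification $\overline\cY\to\PP^n\times T$. Write
\[
K_{\cY}+D=\pi^*(K_\Omega+\dv(tg))-F
\]
with $F$ exceptional, so that $-F$ is $\pi$-ample. Fix a log resolution of $(\Omega,\{tg=0\})$ which is an isomorphism outside $\Sigma$ and on which the preimage of $\Sigma$ is a divisor. Let $H$ be the hyperplane class. Choose an integer $e\geq\max\{\mu,n,\deg g_t\}+2$ so large that:
\begin{enumerate}
\item[(a)] $(e-n-1)\pi^*H-F$ is ample over $T$;
\item[(b)] $e\geq2+\ord_Eg$ for each exceptional divisor $E$ of the resolution.
\end{enumerate}
Replace $g$ by $g+Q+tQ'$, where $Q$ and $Q'$ are general forms of degree $e$ in $\mathbf z$, and shrink $\Omega$. By finite determinacy the family is still $\mu$-constant. By (b), neither the orders $\ord_Eg$ nor the $1$-jet of the equation of the strict transform along the exceptional locus change. So we keep the same log resolution, the same $\cY$ and the same $F$.

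Let $X_{c,t}\subseteq\PP^n$ be the closure of $\{g_t=c\}$, and let $G_{c,t}(z_0,\dots,z_n)$ be its equation. By Bertini's theorem, $X_{0,0}$ is smooth outside the origin. Since $\mu$ is constant, $X_{c,t}$ is smooth for all small $(c,t)$ with $c\neq0$. Its canonical class is ample.

\begin{claim}
For these values of $(c,t)$, the Kodaira--Spencer map is injective.
\end{claim}

\begin{proof}
It suffices to show that $\partial_cG$, $\partial_tG$ and the forms $z_i\,\partial G/\partial z_j$ ($0\leq i,j\leq n$) are linearly independent. This is an open condition, so we check it at $(0,0)$.

A linear vector field killing $G_{0,0}$ fixes the singular point of $X_{0,0}$. It is therefore of the form $\xi+\ell\,\partial/\partial z_0$, where $\xi$ involves only $z_1,\dots,z_n$. Since $G_{0,0}\equiv Q$ modulo $z_0^2$, setting $z_0=0$ gives $\xi Q=0$. As $Q$ defines a smooth hypersurface of degree at least $3$, we get $\xi=0$, and then $\ell=0$. So the $z_i\,\partial G/\partial z_j$ are independent. They all vanish at the singular point, whereas $\partial_cG=-z_0^e$ does not. Finally, $\partial_tG$ is the sum of a fixed form and the general form $Q'$, so it is not in the span of the others.
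\end{proof}

By Proposition \ref{extension}, the family $X_{s^N,t}$ extends to a stable family $\cX$. By uniqueness of stable extensions, the Galois group $\Z/N$ of the base change acts on $\cX$. The pair $(\cX,\{st=0\})$ is lc with relatively ample log canonical class, and the action is free where $s\neq0$. Hence the quotient $\cX'$, with the reduced preimage of $\{ct=0\}$ as boundary, is also lc with relatively ample log canonical class. All its fibres over the $(c,t)$-plane have dimension $n-1$.

Next, blow up in $\overline\cY$ the base locus $\{z_0=Q+tQ'=0\}$ of the pencil. It is smooth for small $t$ and does not meet the exceptional locus. Over a neighbourhood of $(c,t)=(0,0)$ we get a projective family $\cY'$. Let $D'$ be the reduced preimage of $\{ct=0\}$. The pair $(\cY',D')$ agrees with $(\cY,D)$ near $\pi^{-1}(\Sigma)$ and has normal crossings elsewhere, so it is lc. Each fibre embeds in $\overline\cY$, and on it $K_{\cY'}+D'$ is the restriction of the ample class in (a).

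The families $\cX'$ and $\cY'$ agree over $ct\neq0$, so they are isomorphic by (L1). Thus the fibre of $\cY'$ over $(0,0)$ has dimension $n-1$. An exceptional divisor of $\pi$ over $t=0$ would be a subvariety of dimension $n$ of this fibre.
\end{proof}

\begin{remark}
The fibre $Y_0=\dv(t)$ is thus irreducible and reduced. It is normal, because $(\cY,D-\varepsilon\dv(g))$ is plt for small $\varepsilon>0$. By adjunction, $Y_0$ is the lc modification of $(\C^n,g_0^{-1}(0))$ near $\mathbf 0$. In this sense the modification is simultaneous.
\end{remark}

\section{On the complements of the tangent cones}

In this section we study the smooth family
\[
\cU:=\{([\mathbf z],t)\in\PP^{n-1}\times T\mid f_t(\mathbf z)\neq0\}\to T
\]
attached to an algebraic $\mu$-constant family. The argument depends on the logarithmic Kodaira dimension $\bar\kappa$ of the fibres.

\subsection{A compactification with no vertical boundary}

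\begin{proposition}\label{compact}
Suppose that $\bar\kappa(U_{t_0})\geq0$ for some $t_0\in T$, and let $0$ be any point of $T$. Over a neighbourhood of $0$ there are a normal variety $\cS$, projective over $T$, and a reduced divisor $\cB\subseteq\cS$ such that:
\begin{enumerate}
\item $\cS\setminus\cB$ is isomorphic over $T$ to an open subset of $\cU$;
\item $\cB$ is the support of an effective Cartier divisor;
\item $(\cS,\cB+S_0)$ is lc, where $S_0:=\dv(t)$.
\end{enumerate}
In particular, no component of $S_0$ lies in $\cB$.
\end{proposition}

\begin{proof}
We keep the notation of the previous section. Let $\cE$ be the exceptional divisor of the blowing-up of $\Sigma$.

\begin{claim}
The log discrepancy of $\cE$ with respect to $(\cY,D)$ is zero.
\end{claim}

\begin{proof}
Take a non-zero $m$-canonical form on $U_{t_0}$ with logarithmic poles. Pull it back to $\{f_{t_0}\neq0\}\subseteq\C^n$ and multiply it by the $m$th power of $df_{t_0}/f_{t_0}$. We get a form
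\[
h\,(d\mathbf z/f_{t_0})^m,\qquad d\mathbf z:=dz_1\wedge\dots\wedge dz_n,
\]
with logarithmic poles on every log resolution, where $h\neq0$ is a homogeneous polynomial of degree $m(d-n)$. Hence $|h|^{2/m}|f_{t_0}|^{-2\theta}$ is locally integrable for every $\theta<1$. Fix $\theta\in(0,1)$ such that $m(1-\theta)\ord_Eg<1$ for all components $E$ of $D$.

Let $\sigma\mapsto t(\sigma)$ parametrize a neighbourhood of $t_0=t(0)$. By Theorem \ref{thmFP}, the function $\sigma^{-d}g_{t(\sigma)}(\sigma\mathbf z)$ is holomorphic, and it equals $f_{t_0}$ for $\sigma=0$. Extend $h$ from $\sigma=0$ by (L3), apply Fubini's theorem, and rescale $\mathbf z$. For almost all $t$ near $t_0$ we obtain a germ $h_t$ of order at most $m(d-n)$ such that $|h_t|^{2/m}|g_t|^{-2\theta}$ is integrable near $\mathbf 0$.

Take such a $t$ general. Since orders of vanishing are integers, the choice of $\theta$ shows that $h_t(d\mathbf z/g_t)^m$ is a section of $m(K_{Y_t}+D_t)$, where $(Y_t,D_t)$ is the fibre of $(\cY,D)$. Let $a\geq0$ be the log discrepancy in question. Computing the order of this form along the divisor of the point blowing-up gives
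\[
ma\leq\ord_{\mathbf 0}h_t+mn-md\leq0.\qedhere
\]
\end{proof}

For small $\varepsilon>0$ the pair $(\cY,D-\varepsilon\dv(tg))$ is klt, and $\cE$ has log discrepancy $\varepsilon d<1$ with respect to it. Let $\cZ\to\cY$ be given by (L2). By the claim, the crepant pull-back of $D$ is the reduced support of $\dv(tg)$. By Theorem \ref{simult} it can be written as
\[
\cE+D''+\dv(t),
\]
where $D''$ consists of the components of $\dv(g)$ other than $\cE$.

On $\cZ^\circ:=\cZ\setminus D''$ we have $\dv(g)=d\,\cE$, so $g$ divides every monomial of degree $d$ in $\mathbf z$. As $g\in(z_1,\dots,z_n)^d$, it generates the pull-back of this ideal. Hence $\cZ^\circ$ maps to the blowing-up of $\Sigma$, avoiding the strict transform of $\{g=0\}$. This birational morphism contracts no divisor and has a smooth target. By purity of the exceptional locus and Zariski's main theorem, it is an open immersion. In particular $\cE\setminus D''$ is an open subset of $\cU$.

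Let $\cS$ be the normalization of $\cE\subseteq\cZ$, and let $\cB$ be the reduced preimage of $D''$. Then (1) holds, and (2) holds because $\cZ$ is $\Q$-factorial. The different of $D''$ on $\cS$ vanishes outside $\cB$, where $\cZ$ and $\cE$ are smooth. It has coefficient $1$ along $\cB$, where two reduced boundary components meet \cite[Theorem 2.31]{K1}. So (3) follows by adjunction.
\end{proof}

\subsection{The case $\bar\kappa\geq0$}

From now on, $n=3$.

\begin{proposition}\label{nonneg}
If $\bar\kappa(U_{t_0})\geq0$ for some $t_0\in T$, then the homotopy types of $U_t$ and $\widetilde U_t$ are independent of $t\in T$.
\end{proposition}

\begin{proof}
It suffices to compare an arbitrary fibre $U_0$ with the nearby ones. Take $(\cS,\cB)$ from Proposition \ref{compact}, and put $S_t^\circ:=S_t\setminus\cB$. This is a dense Zariski open subset of $U_t$.

An lc surface pair with two reduced boundary branches, one of them Cartier, is smooth with normal crossings \cite[Theorem 2.31]{K1}. Apply this at the generic points of $\cB\cap S_0$. We find a finite set $\Pi\subseteq\cB\cap S_0$ such that $\cS$ and $\cB$ are smooth over $T$ along $S_0\setminus\Pi$.

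Consider the functions $\sum|h_i|^2$, where the $h_i$ are local generators of the ideal of $\cB$. Glue them by a partition of unity which is locally constant near $\Pi$. We obtain a function $\rho\geq0$ near $S_0$ whose zero set is $\cB$. Near $\Pi$ it is real analytic and plurisubharmonic. Near the other points of $\cB\cap S_0$ it is a positive smooth function times $|b|^2$, where $b$ is a coordinate on the fibres.

Choose $\varepsilon>0$ so small that $\rho|_{S_0^\circ}$ has no critical value in $(0,\varepsilon]$ and that, for all small $t$, the critical points of $\rho|_{S_t^\circ}$ with $\rho\leq\varepsilon$ lie near $\Pi$. Put
\[
K_t:=S_t\cap\{\rho\geq\varepsilon\}\subseteq U_t,\qquad N_t:=U_t\setminus\Int K_t .
\]

\begin{claim}\label{onto}
For all small $t$, the inclusion $\partial K_t\subseteq N_t$ is bijective on components and surjective on their fundamental groups.
\end{claim}

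\begin{proof}
By real analyticity, the critical values of $\rho|_{S_t^\circ}$ do not accumulate at $0$. So the critical set in $\{0<\rho\leq\varepsilon\}$ is compact. A small perturbation makes $\rho$ a Morse function which is strictly plurisubharmonic near its critical points. Its indices are then at most $2$, and those of $-\rho$ are at least $2$. Hence $S_t^\circ\setminus\Int K_t$ is obtained from $\partial K_t$ by attaching cells of dimension at least $2$. Finally, $S_t^\circ\setminus\Int K_t$ is the complement in the manifold $N_t$ of a nowhere dense complex analytic subset.
\end{proof}

\begin{claim}\label{sofic}
Each component of $N_0$ has a sofic fundamental group.
\end{claim}

\begin{proof}
Let $S$ be the normalization of $S_0$, and let $B:=S\setminus S_0^\circ$. By Proposition \ref{compact} and adjunction, $B$ is a curve and $(S,B)$ is lc. At each point of $B$, such a pair is a finite quotient of $\C^2$ with one or two coordinate axes \cite[\S3.3]{K1}. So the local fundamental groups of $S\setminus B$ are virtually abelian.

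The set $S_0^\circ\setminus\Int K_0$ is a punctured regular neighbourhood of $B$. Passing from it to $N_0$ kills the meridians of the curves in $U_0\setminus S_0^\circ$. The rational map $U_0\dashrightarrow S$ sends a general point of such a curve to a point of $B$, so its meridian lies in the local group at that point. Mark these points, the singular points of $S$ and of $B$, and at least one point on every component of $B$.

The punctured neighbourhood now decomposes along tori into the local complements at the marked points and trivial circle bundles over punctured curves. This gives a finite graph of groups with edge groups $\Z^2$, in which the edge maps need not be injective. First kill the meridians in the local groups. Then, whenever an element of an edge group dies in an adjacent vertex group, kill it in the edge group and in the other vertex group. This does not change the total group. The process stops because $\Z^2$ is noetherian.

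We end with a graph of groups with injective edge maps and abelian edge groups. Each vertex group is virtually abelian, or is a central extension by a cyclic group of the group of an orientable $2$-orbifold. Such an orbifold group has a free normal subgroup with virtually abelian quotient, namely the commutator subgroup of a torsion-free normal subgroup of finite index. The central extension splits over this free subgroup. The claim now follows from (G1).
\end{proof}

The function $\psi:=\log(\|\mathbf z\|^{2d}/|f_t|^2)$ is a strictly plurisubharmonic exhaustion of each $U_t$, with finitely many critical values. Choose $R$ larger than its critical values on $U_0$ and than its maximum on $K_0$, and put
\[
A_t:=N_t\cap\{\psi\leq R\}.
\]
Then $A_0$ is a deformation retract of $N_0$. By Ehresmann's theorem the pairs $(K_t\cup A_t,K_t)$ form a trivial family for small $t$. By Morse theory, $N_t$ is obtained from $A_t$, up to homotopy, by attaching finitely many cells of dimension at most $2$.

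Claim \ref{onto}, applied at $0$ and at $t$, shows that $A_t\subseteq N_t$ is bijective on components and surjective on fundamental groups. We may therefore cancel the $0$-cells. If a component has $k_1$ cells of dimension $1$ and $k_2$ cells of dimension $2$, then the boundary map $\Z^{k_2}\to\Z^{k_1}$ is onto, so $k_2\geq k_1$. Summing over the components and using Theorem \ref{thmFP}, we get
\[
\sum(k_2-k_1)=\chi(U_t)-\chi(U_0)=0 .
\]
Hence $k_1=k_2$ for each component, and the boundary matrix is invertible. By Claim \ref{sofic} and (G2), the inclusion $A_t\subseteq N_t$ is also injective on fundamental groups.

On the universal covering of a component with group $G$, the relative chain complex is therefore a surjection $(\Z G)^{k_1}\to(\Z G)^{k_1}$. It is bijective by (G3). By Whitehead's theorem, $A_t\subseteq N_t$ is a homotopy equivalence. Gluing back $K_t$ gives
\[
U_0\simeq K_0\cup A_0\cong K_t\cup A_t\simeq U_t .
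\]
The $\widetilde U_t$ form a covering of $\cU$, so this equivalence lifts to them.
\end{proof}

\subsection{The case $\bar\kappa=-\infty$}

\begin{proposition}\label{negative}
Let $f$ be a form of degree $d$ on $\C^3$ whose complement $U\subseteq\PP^2$ has $\bar\kappa(U)=-\infty$. Then $d$ and the mod $2$ Betti numbers of $\widetilde U=f^{-1}(1)$ determine the homotopy types of $U$ and $\widetilde U$.
\end{proposition}

\begin{proof}
By the theorem of Miyanishi and Sugie, $U$ has an $\mathbb A^1$-fibration onto a smooth rational curve, and every fibre is a disjoint union of affine lines, possibly multiple \cite[Chapter 3]{Mi}. The group $\Pic U$ is generated by the components of the fibres, and the relations come from rational functions on the base. It is also finite and generated by $\mathcal O(1)$. Hence the base is $\PP^1$ minus $r\geq1$ points, all fibres are irreducible, and $\Pic U=\bigoplus\Z/m_j$, where the $m_j$ are their multiplicities. As this group is cyclic, the $m_j$ are pairwise coprime.

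Up to homotopy, filling in a fibre amounts to attaching a transversal disc. So $U$ is homotopy equivalent to a wedge of $r-1$ circles and of the complexes $M_j:=S^1\cup_{m_j}D^2$. In particular $b_1(U)=r-1$, so the curve $f=0$ has $r$ components. Each of the $r$ missing members of the pencil contains one of them, and no other member does. The multiple fibres are therefore multiple members of a pencil on $\PP^2$. The complement of the base points is simply connected, so the orbifold fundamental group of $\PP^1$ with weights $m_j$ is trivial. Thus there are at most two multiple fibres. Allowing the value $1$, we call the multiplicities $m_1$ and $m_2$.

The covering $\widetilde U\to U$ is given by a class in $H^1(U;\Z/d)$ whose Bockstein is $\pm c_1(\mathcal O(1))$. This generates $H^2(U;\Z)=\Z/m_1\oplus\Z/m_2$. So the preimage of $M_j$ consists of $d/m_j$ copies of its universal covering, which is homotopy equivalent to a wedge of $m_j-1$ spheres. It follows that the components of $\widetilde U$, which are mutually homeomorphic, are homotopy equivalent to wedges of circles and $2$-spheres. This proves the assertion for $\widetilde U$. Moreover,
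\[
\chi(\widetilde U)=d(2-r),\qquad b_2(\widetilde U)=d\Big(2-\frac{m_1+m_2}{m_1m_2}\Big).
\]
The fraction is in lowest terms, so these numbers determine $r$ and $\{m_1,m_2\}$.
\end{proof}

\section{Construction of $\mu$-Zariski pairs of surfaces}

We now prove the main theorem, and then show by an example that the conclusions of its two parts cannot be made the same.

\subsection{The separation theorem}

Let $g_0$ and $g_1$ be any two germs on $(\C^3,\mathbf 0)$ defining isolated singularities. Let $f_0,f_1$ be their initial forms and $C_0,C_1\subseteq\PP^2$ the corresponding reduced curves.

\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item If $g_0$ and $g_1$ lie in the same path-connected component of the $\mu$-constant stratum, then there are homotopy equivalences
\[
\PP^2\setminus C_0\simeq\PP^2\setminus C_1\qquad\text{and}\qquad f_0^{-1}(1)\simeq f_1^{-1}(1).
\]
\item If they lie in the same path-connected component of the $\mu^*$-constant stratum, then $C_0$ and $C_1$ are joined by an equisingular path of curves. In particular, $(\PP^2,C_0)$ and $(\PP^2,C_1)$ are homeomorphic.
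\end{enumerate}
\end{theorem}

\begin{proof}
By \S\ref{families} we may assume that the germs belong to an algebraic family. If $\bar\kappa(U_t)\geq0$ for some $t$, then (1) is Proposition \ref{nonneg}. Otherwise it follows from Theorem \ref{thmFP} and Proposition \ref{negative}.

For (2), we work near an arbitrary point $0\in T$. The sections of the $g_t$ by a general plane form a $\mu$-constant family of plane curve germs. They are equisingular \cite{LR}, so they have the same number $\delta$ of distinct tangents. Thus $\deg C_t=\delta$ for all small $t$. The limit of $C_t$ as $t\to0$ has degree $\delta$ and support $C_0$, so it equals $C_0$. We have
\[
\chi(C_t)=3\delta-\delta^2+\sum_p\mu(C_t,p),
\]
and $\chi(C_t)=3-\chi(U_t)$ is constant. So the total Milnor number of $C_t$ is constant. As in the last step of \cite{EO}, the singular points then cannot split \cite{Le}, and the family $C_t$ is equisingular.
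\end{proof}

\begin{example}
Let $R_0$ and $R_1$ define Zariski's two sextics with six cusps, whose groups are $\Z/2*\Z/3$ and $\Z/6$ (see \cite{Z,O4}). For $k,m\geq1$, put
\[
g_j:=R_j^k+h,
\]
where $h$ is a general form of degree $6k+m$. On the point blowing-up, with exceptional divisor $v=0$, the function $g_j$ is $v^{6k}(R_j^k+v^mh)$. Its local type is constant on four strata: the complement of the curve, the cusps, the points $R_j=h=0$, and the rest of the curve. These types and the Euler characteristics of the strata do not depend on $j$. So the zeta-functions agree by A'Campo's formula \cite{A}. The general plane sections are equisingular, so the $\mu^*$-sequences agree too. By Theorem \ref{main}, $(g_0,g_1)$ is a $\mu$-Zariski pair. For $k\geq2$, both tangent cones are everywhere non-reduced.
\end{example}

\subsection{A $\mu^*$-Zariski pair which is not a $\mu$-Zariski pair}

\begin{theorem}\label{sharp}
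There are germs $g_0,g_1$ of multiplicity $26$, with the same $\mu^*$-sequence and joined by a $\mu$-constant path, such that $(C_0,C_1)$ is a Zariski pair. They form a $\mu^*$-Zariski pair but not a $\mu$-Zariski pair.
\end{theorem}

The construction uses a pyramid of height one, as in Oka's negligible truncations \cite{O1}.

\begin{proof}
Put Zariski's sextics in general position in $\C^2$, with affine equations $R_j(\xi,Z)=0$. Let $D_j$ be the curve $R_j(X^2,Z)=0$. It is irreducible and has twelve cusps. By \cite{OS}, adding the line $\xi=0$ to a sextic multiplies its group by $\Z$. Passing to the double covering and filling in the line, we see that $\pi_1(\C^2\setminus D_j)$ is the affine group of the $j$th sextic. This group is non-abelian for $j=0$ and abelian for $j=1$.

Let $F:=R_0(X^2,Z)R_1(X^2,Z)$. For the weights $(1,2)$, its top form is, up to a constant, $\prod_{i=1}^{12}(Z-c_iX^2)$ with distinct $c_i$. For $(t,\alpha,\beta)\in\C^3$, define
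\begin{align*}
F_{t,\alpha,\beta}(X,Z)&:=F(X,Z+tX^2+\alpha X+\beta),\\
g_{t,\alpha,\beta}(x,y,z)&:=y^{26}F_{t,\alpha,\beta}(x/y,z/y)+x^{27}+z^{55}.
\end{align*}

\begin{claim}
For general $(\alpha,\beta)$, the Milnor number of $g_{c_i,\alpha,\beta}$ is finite and equal to that of the general member of this family.
\end{claim}

\begin{proof}
For the general member, the Newton boundary has the vertices
\[
A=(27,0,0),\quad B=(0,26,0),\quad E=(0,0,55),\quad P=(24,2,0),\quad Q=(0,14,12).
\]
Its $2$-dimensional faces are $BPQ$, $APQ$ and $AQE$, and the first two have the weights $(1,1,1)$ and $(2,3,1)$. For $t=c_i$ the vertex $P$ is replaced by $P'=(23,3,0)$ and $P''=(22,3,1)$. The faces are then $BP'P''Q$, $AP'P''$, $AP''Q$ and $AQE$.

The two polyhedra differ by the tetrahedron $APP'P''$. It has volume $1/6$, and its face in the plane $z=0$ has area $1/2$. So the two Newton numbers are equal.

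In both cases the function is convenient, and it is non-degenerate on every face except the one of weight $(1,1,1)$. For the edges, this holds because the $c_i$ are distinct, the line $\xi=0$ is general, and $\beta$ is general. Each of the other $2$-dimensional faces is the cone from the single monomial $x^{27}$ over an edge, and hence is non-degenerate.

The singular points $p$ of the affine curve $F_{t,\alpha,\beta}=0$ lie in the torus, and their analytic types do not depend on the parameters. At such a point the pull-back of the function to the blowing-up is $y^{26}(F_{t,\alpha,\beta}+y\cdot\text{unit})$. So the strict transform is smooth there, the singularity at the origin is isolated, and the local zeta-function $\zeta_p$ of the pull-back does not depend on the parameters. Oka's formula (\cite{O2}; see \cite[\S2.6]{EO}) gives the zeta-function at the origin as
\[
\zeta_\Gamma(\tau)\prod_p(1-\tau^{26})^{\mu_p}\zeta_p(\tau).
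\]
Here $\mu_p$ is the Milnor number of the curve at $p$, and $\zeta_\Gamma$ is the zeta-function of a non-degenerate function with the same Newton boundary. The degree of $\zeta_\Gamma$ depends only on the Newton number \cite{Ku}. Comparing degrees proves the claim.
\end{proof}

Let $g_j:=g_{c_i,\alpha,\beta}$, where $(\alpha,\beta)$ is general and $c_i$ is one of the six numbers coming from $R_j$. By the claim, both germs lie in the Zariski open subset of $\C^3$ on which the Milnor number is minimal. So they are joined by a $\mu$-constant path, and they have the same zeta-function \cite{LR}.

The curve $C_j$ has three components: the line $L=\{y=0\}$, the closure of a copy of $D_j$, of degree $11$, and the closure of a copy of $D_{1-j}$, of degree $12$. In $\C^2$ the last two have twelve cusps each and meet transversally in $72$ points. At $(0:0:1)$ they have five and six smooth branches respectively, all simply tangent to $L$ and to each other. The component of degree $11$ crosses $L$ transversally at one more point. So $C_0$ and $C_1$ have the same combinatorics.

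A homeomorphism $(\PP^2,C_0)\to(\PP^2,C_1)$ would preserve the components and their degrees. It would induce an isomorphism $\pi_1(\C^2\setminus D_0)\cong\pi_1(\C^2\setminus D_1)$, which is impossible. Hence $(C_0,C_1)$ is a Zariski pair.

A general plane section of $g_j$ consists of $23$ smooth branches and one branch of type $y^3+x^4$, with distinct tangents. So $g_0$ and $g_1$ have the same $\mu^*$-sequence. By Theorem \ref{main}(2), they lie in different components of the $\mu^*$-constant stratum.
\end{proof}

\begin{remark}
In this example the complements of $C_0$ and $C_1$ are isomorphic. In general Theorem \ref{main}(1) gives only a homotopy equivalence, and we do not know whether the complements are always homeomorphic. Nor do we know whether Theorem \ref{main}(1) holds for $n\geq4$. Theorem \ref{simult} and Proposition \ref{compact} are valid there, but Propositions \ref{nonneg} and \ref{negative} use that the $U_t$ are surfaces.
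\end{remark}

\end{document}
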